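\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\UB}{\mathsf{UB}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\ins}{\trianglelefteq}

\begin{document}

\title{Universally Baire sets and determinacy in $L(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in $\ZFC$ that if every set of reals in $L(\R)$ is universally Baire, then $\AD$ holds in $L(\R)$ and set forcing cannot change the theory of $L(\R)$ with real parameters.
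\end{abstract}
\maketitle

\section{Introduction}

Large cardinals have three basic consequences for $L(\R)$.

\begin{theorem}[Martin--Steel, Woodin; see \cite{Larson}]
Assume that there is a proper class of Woodin cardinals. Then all sets of reals in $L(\R)$ are universally Baire, $\AD$ holds in $L(\R)$, and set forcing cannot change the theory of $L(\R)$ with real parameters.
\end{theorem}

Tanno derived the first consequence from a combinatorial hypothesis. Write $\mathcal I^\kappa_\lambda$ for the tower of the nonstationary ideals on $\mathcal P_\kappa(V_\alpha)$, $\kappa\leq\alpha<\lambda$.

\begin{theorem}[Tanno \cite{Tanno}]\label{tanno}
Suppose that $\lambda$ is inaccessible and that, for unboundedly many successor cardinals $\kappa<\lambda$, the tower $\mathcal I^\kappa_\mu$ is presaturated for $\mu=\lambda$ and for unboundedly many inaccessible $\mu<\lambda$. Then all sets of reals in $L(\R)$ are $\lambda$-universally Baire.
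\end{theorem}

He asks which conditions on towers give the generic absoluteness of $L(\R)$, and whether his hypothesis does. Behind this lies a more basic question: does universal Baireness itself imply the other two consequences? Those two are known to be equivalent, as was conjectured in Feng--Magidor--Woodin \cite{FMW}.

\begin{theorem}[Woodin, Steel \cite{MoreWoodins}]\label{steelwoodin}
Let $\Omega$ be measurable. The theory of $L(\R)$ is unchanged by all posets in $V_\Omega$ if and only if all these posets force that $\AD$ holds in $L(\R)$.
\end{theorem}

Steel deduces that $\AD$ holds in $L(\R)$ if all its sets of reals are \emph{weakly homogeneous}. For such sets, the canonical extension to a forcing extension commutes with projection, and generic absoluteness follows. Universal Baireness gives no such guarantee. A universally Baire relation with domain $\R$ may acquire empty sections after forcing. In the presence of Woodin cardinals the two notions agree, but we know of no earlier argument that obtains even one Woodin cardinal from universal Baireness of the sets in $L(\R)$ alone.

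We answer the question with no large cardinal assumption. Let $\UB$ denote the statement that every set of reals in $L(\R)$ is universally Baire.

\begin{theorem}\label{main}
Assume $\UB$. Then the following hold.
\begin{enumerate}
\item $\AD$ holds in $L(\R)$.
\item Whenever $V[G]\subseteq V[G][H]$ are set generic extensions, there is an elementary embedding from $L(\R)^{V[G]}$ to $L(\R)^{V[G][H]}$.
\end{enumerate}
\end{theorem}

Together with known results, this determines the exact strength of $\UB$.

\begin{cor}\label{equiv}
The following are equivalent.
\begin{enumerate}
\item $\UB$.
\item $\AD$ holds in the $L(\R)$ of every set generic extension.
\item $M_\omega^\#$ exists and is iterable for trees of every set length.
\end{enumerate}
In particular, $\UB$ is preserved by set forcing. If there is a proper class of measurable cardinals, then $\UB$ is also equivalent to the generic absoluteness of the theory of $L(\R)$.
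\end{cor}

Theorem \ref{main} also answers Tanno's question. Any condition that gives the conclusion of Theorem \ref{tanno} gives generic absoluteness up to $\lambda$.

\begin{cor}\label{local}
Suppose that $\lambda$ is inaccessible and all sets of reals in $L(\R)$ are $\lambda$-universally Baire. Then $\AD$ holds in $L(\R)$, and no poset in $V_\lambda$ changes the theory of $L(\R)$ with real parameters.
\end{cor}

The proof is a core model induction. As in the proof of Theorem \ref{steelwoodin}, we play the inductive definition of the core model $K$ against weak covering. There, generic absoluteness transfers the definition to a generic extension. Here we only know that generic extensions of countable hulls contain all reals \emph{definable} in $L(\R)$ from their reals. The new ingredient is a basis theorem, Theorem \ref{basis}, which provides definable witnesses for the quantifier in the definition of $K$. Its proof combines two known ideas: leftmost embeddings, as in the weak Dodd--Jensen lemma \cite{NS}, and descent in the background universe, as in \cite{Mitchellorder} and \cite[\S9]{CMIP}.

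Section 2 collects the results that we quote about universally Baire sets and core models.

Section 3 extracts from $\UB$ the closure property of countable models just mentioned.

Section 4 recalls the inductive definition of $K$ and shows that a failure of its main clause has a witness in a Suslin set of $L(\R)$.

Section 5 proves the basis theorem.

Section 6 proves a correctness theorem for $K$ and derives Theorem \ref{main}.

\section{Preliminaries}

We work in $\ZFC$, and $\R$ is $\omega^\omega$. For mice and iteration trees we follow \cite{Outline}, and for core models \cite{CMIP}. Throughout, $\OD(x)$ means ordinal definable from $x$ \emph{in $L(\R)$}.

A \emph{model} is a transitive model of a large enough finite part of $\ZFC$. A \emph{hull} of a transitive structure $H$ is a countable transitive $N$ with an elementary embedding $\pi\colon N\to H$. The hull \emph{contains} $u$ if $u\in\operatorname{ran}(\pi)$, and then $\bar u=\pi^{-1}(u)$. Generic filters over countable models are taken in $V$.

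\begin{definition}
Trees $S,T$ form a \emph{$\kappa$-pair} for $A\subseteq\R$ if $p[S]=A$, $p[T]=\R\setminus A$, and $\Coll(\omega,\kappa)$ forces $p[S]\cup p[T]=\R$. The set $A$ is \emph{$\lambda$-universally Baire} if it has a $\kappa$-pair for all $\kappa<\lambda$, and \emph{universally Baire} if it has one for all $\kappa$.
\end{definition}

The \emph{digit sets} of a function $f\colon\R\to\R$ are the sets $\{x\mid f(x)(n)=m\}$.

\begin{lemma}\label{capture}
Let $N$ be a hull of a model, and let $M$ be an extension of $N$ by a poset of size at most $\bar\kappa$.
\begin{enumerate}
\item If $N$ contains a $\kappa$-pair $S,T$ for $A$, then $A\cap M=p[\bar S]\cap M$.
\item If $N$ contains a sequence of $\kappa$-pairs for the digit sets of $f$, then $M$ is closed under $f$ and computes $f$ from the collapsed trees.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $p[\bar S]\subseteq A$ and $p[\bar T]\subseteq\R\setminus A$, and these projections cover $\R\cap M$. This gives (1), and (2) follows.
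\end{proof}

By an \emph{operator} we mean a core model induction operator $F$ that belongs to $L(\R)$; see \cite{CMI,Wilson,TW,ST}. It is defined on the cone of countable sets above some parameter, and it supplies either a mouse or a part of an iteration strategy. It condenses finely, relativizes well, and determines itself on generic extensions. Each value $F(X)$ is coded by its theory with parameters from $X$.

An $F$-premouse is built with $F$ in place of rudimentary closure. Its \emph{base} will always be a self-wellordered transitive set in the cone of $F$. Iterability includes the demand that all iterates be $F$-premice. We say that $M_1^{F,\#}(a)$ \emph{exists} if there is an $(\omega_1+1)$-iterable $F$-premouse over $a$ that is not $1$-small.

The next fact is Woodin's core model induction in $L(\R)$. See \cite{CMI}, and also \cite{PFA,Wilson,TW}.

\begin{fact}\label{cmi}
If $M_1^{F,\#}(a)$ exists for every operator $F$ and every countable base $a$, then $\AD$ holds in $L(\R)$.
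\end{fact}

As in those sources, we use core model theory in its relativization to $F$-premice. The references below are to the original proofs. In Facts \ref{js} and \ref{K}, we assume that $F$ has been extended, with the same properties, to $V$ and to $V_\Omega$ respectively.

\begin{fact}[Jensen--Steel \cite{JS}]\label{js}
Let $X$ be a base. Suppose that no proper class $F$-premouse over $X$ has a Woodin cardinal above $X$. Then some iterable proper class $F$-premouse over $X$ computes the successors of all singular cardinals above $|X|$ correctly.
\end{fact}

\begin{fact}[Steel \cite{CMIP}, Mitchell--Schimmerling--Steel \cite{MSS}]\label{K}
Suppose that $\Omega$ is measurable, $a$ is a countable base, and $M_1^{F,\#}(a)$ does not exist. Then the models $K^c$ and $K$ of height $\Omega$, built over $a$ relative to $F$, are $(\Omega+1)$-iterable and have no Woodin cardinals. Moreover:
\begin{enumerate}
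\item Forcing with a poset in $V_\Omega$ preserves the hypothesis and does not change $K$.
\item $(\lambda^+)^K=\lambda^+$ for every singular strong limit cardinal $\lambda<\Omega$.
\item There are a weasel $W$ in which $\Omega$ is thick and an elementary $j\colon W\to K^c$ such that $W|\omega_1=K|\omega_1$, and each element of $W|\omega_1$ is definable in $W$ from members of any given thick class.
\end{enumerate}
\end{fact}

The remaining facts are needed only after $\AD$ has been obtained.

\begin{fact}\label{after}
\begin{enumerate}
\item \textup{(Feng--Magidor--Woodin \cite{FMW})} If all $\mathbf\Sigma^1_2$ sets are universally Baire, then every set has a sharp.
\item \textup{(Solovay; see \cite{MS})} If $\R^\#$ exists and $\AD$ holds in $L(\R)$, then every set of reals in $L(\R)$ has a scale each of whose norms is in $L(\R)$.
\item \textup{(Woodin; see \cite{MoreWoodins,Outline,SW})} Statements (2) and (3) of Corollary \ref{equiv} are equivalent, and they imply $\UB$.
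\end{enumerate}
\end{fact}

\section{Full models}

We assume $\UB$ in this section. For $x\in\R$, let $C(x)$ be the set of $\OD(x)$ reals.

\begin{definition}
A countable model $M$ is \emph{full} if, for each real $x\in M$, the set $C(x)$ belongs to $M$ and is countable in $M$.
\end{definition}

\begin{lemma}\label{full}
For every infinite cardinal $\lambda$ there are $\theta>\lambda^+$ and $u\in V_\theta$ with the following property. If $N$ is a hull of a model $H\supseteq V_\theta$, $N$ contains $\lambda$ and $u$, and $g$ is $\Coll(\omega,\bar\lambda)$-generic over $N$, then $N[g]$ is full.
\end{lemma}

\begin{proof}
Let $c_x\colon\gamma_x\to C(x)$ enumerate $C(x)$ in its canonical wellorder. The following sets are in $L(\R)$, where $w$ ranges over codes of countable ordinals $|w|$:
\begin{align*}
A&=\{(x,w,n,m)\mid |w|<\gamma_x\land c_x(|w|)(n)=m\},\\
D&=\{(x,w)\mid |w|\geq\gamma_x\}.
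\end{align*}
Put $\kappa=(2^\lambda)^+$. Let $u$ consist of $\kappa$-pairs for $A$ and $D$, and take $\theta>\kappa$ with $u\in V_\theta$.

Fix a real $x\in N[g]$. By Lemma \ref{capture}, $c_x\res\bar\kappa$ belongs to $N[g][h]$ for every $\Coll(\omega,\bar\kappa)$-generic $h$. Taking two mutually generic filters, we see that it belongs to $N[g]$. It is injective, and $N[g]$ has fewer than $\bar\kappa$ reals. Hence $\gamma_x<\bar\kappa$ and $c_x\in N[g]$.

Now $N[g][h]$ has a real $w$ with $(x,w)\in D$. So the section at $x$ of the collapsed tree for $D$ is illfounded, and it has a branch in $N[g]$. Thus there is such a $w$ in $N[g]$, and $\gamma_x$ is countable there.
\end{proof}

The next lemma is a standard use of universal Baireness; compare \cite{SZ}.

\begin{lemma}\label{extend}
Every operator $F$ extends to all sets in its cone. The extension condenses finely, relativizes well, and determines itself on generic extensions.
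\end{lemma}

\begin{proof}
Let $f\in L(\R)$ send each code of a countable $X$ to the corresponding code of the theory of $F(X)$. Given an arbitrary $X$ in the cone, take $\kappa\geq|\mathrm{trcl}(X)|$ and $\kappa$-pairs for the digit sets of $f$. Let $N$ be a hull of a large rank that contains these objects and the parameter of $F$.

By Lemma \ref{capture}, the collapsed trees compute $F(\bar X)$ from any generic enumeration of $\bar X$. The result does not depend on the enumeration, so it lies in $N$. By elementarity, the same computation in $V$ produces a structure $F(X)$, which collapses to $F(\bar X)$ in every such hull. In particular it does not depend on the trees. A counterexample to one of the three properties would collapse to a countable counterexample.
\end{proof}

We do not assume that $V$ has a measurable cardinal. The following lemma lets us pass to an inner model that has one.

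\begin{lemma}\label{measurable}
For every operator $F$ and every base $X$, some proper class $F$-premouse over $X$ has a measurable cardinal above $X$.
\end{lemma}

\begin{proof}
First observe that any $\omega_1$-iteration strategy $\Sigma\in L(\R)$ for a countable premouse extends to trees $\cT$ of length $\omega_1$. To see this, apply Lemma \ref{full} with $\lambda=\omega_1$ to a hull $N$ containing $\cT$ and a real from which $\Sigma$ is $\OD$. The branch $\Sigma(\bar\cT)$ lies in every $N[g]$, hence in $N$. By elementarity $\cT$ has a cofinal branch.

Suppose that the lemma fails. Let $L^*$ be the premouse given by Fact \ref{js}, and let $\lambda>|X|$ be singular. Since $L^*$ has no measurable cardinal above $X$, no extender on its sequence has critical point below $\lambda$ and index above $\lambda$. Fix a real $z$ such that the original operator is $\OD(z)$. Take $N$ and $g$ as in Lemma \ref{full}, with $N$ containing $z$ and $L^*|\lambda^+$. Let $P$ be the collapse of $L^*|\lambda^+$.

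Consider the countable sound $F$-premice that extend $P|\bar\lambda$, project to $\bar\lambda$, have no extender overlapping $\bar\lambda$, and have an $\omega_1$-strategy above $\bar\lambda$ in $L(\R)$. Any two can be compared, so one is an initial segment of the other. Hence each is determined by its height. If $x\in N[g]$ codes $P|\bar\lambda$ and $z$, then the theory of each, with parameters from $P|\bar\lambda$, is coded by a real in $C(x)$.

The levels of $P$ that project to $\bar\lambda$ are among these premice. Indeed, they embed into levels of $L^*$, and their strategies are guided by $Q$-structures constructed from $F$. In $N[g]$ there are uncountably many such levels, because $(\lambda^+)^{L^*}=\lambda^+$. This contradicts fullness.
\end{proof}

\section{Strong premice}

In Sections 4 and 5 we do not assume $\UB$. We assume instead:

\begin{center}
$(\ast)$\quad $\Omega$, $F$ and $a$ satisfy the hypothesis of Fact \ref{K}.
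\end{center}

Fix $K$, $W$ and $j$ as in that fact, and a real $z$ coding $a$ such that the countable part of $F$ is $\OD(z)$. All premice are $1$-small and over $a$. We count the height of $a$ as the least cardinal of every premouse.

\begin{definition}
An $F$-premouse is \emph{suitable} if it is passive, satisfies $\ZFC^-$, and has a largest cardinal but no Woodin cardinal. Let $\alpha<\omega_1$ be a cardinal of $K$. An \emph{$\alpha$-candidate} is a suitable $F$-premouse $P$ such that $\alpha$ is a cardinal of $P$ and $P|\alpha=K|\alpha$.
\end{definition}

Below, $\theta<\Omega$ ranges over large successor cardinals of $W$, so that $W|\theta$ is suitable.

Let each of $B$ and $Q$ be an $\alpha$-candidate or $W$. A tree on the phalanx $(B,Q,\alpha)$ is normal, takes its first extender from $Q$, and uses only indices above $\alpha$. It applies to $B$ exactly the extenders with critical point below $\alpha$. We use the following terms for putative trees.
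\begin{itemize}
\item A tree is \emph{straight} if its main branch starts from $Q$ and does not drop. Its embedding $i^\cT$ is then elementary and is the identity on $\alpha$.
\item A tree is \emph{correct} if all its models are wellfounded $F$-premice.
\item A tree is \emph{bad} if either its last model is the first one that violates correctness, or it is correct, has limit length, and has no cofinal branch that keeps it correct.
\end{itemize}

A correct tree $\cT$ has at most one cofinal branch that keeps it correct. By $1$-smallness, the $Q$-structure of such a branch is obtained by applying $F$ repeatedly to the common part $\mathcal M(\cT)$, so it does not depend on the branch. A phalanx is \emph{iterable} if it has no bad tree of length less than $\Omega$. Since $V_\Omega$ is closed under $F^\#$, a bad tree remains bad when collapsed in a hull.

\begin{definition}[Steel]
A countable $\alpha$-candidate $P$ is \emph{$\alpha$-strong} if there are a correct normal tree $\cU$ on $W$ of successor length less than $\Omega$, using only indices above $\alpha$, and an elementary embedding from $P$ to an initial segment of its last model that is the identity on $\alpha$.
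\end{definition}

An $\alpha$-strong candidate is $\beta$-strong for every cardinal $\beta<\alpha$ of $K$. Every hull of $W|\theta$ containing all ordinals $\leq\alpha$ is $\alpha$-strong. The next fact is the inductive definition of $K$.

\begin{fact}[Steel {\cite[\S6]{CMIP}}]\label{inductive}
Let $\alpha<\omega_1$ be a cardinal of $K$.
\begin{enumerate}
\item The following are equivalent for a countable $\alpha$-candidate $P$.
\begin{enumerate}
\item $P$ is $\alpha$-strong.
\item $(W,P,\alpha)$ is iterable.
\item There is no countable bad tree on $(Q,P,\alpha)$, whenever $Q$ is a countable $\alpha$-candidate that is $\beta$-strong for all cardinals $\beta<\alpha$ of $K$.
\end{enumerate}
\item The levels of $K$ that project to $\alpha$ are exactly the levels of $\alpha$-strong candidates that project to $\alpha$.
\end{enumerate}
Consequently $K|\omega_1$ and the relation ``$P$ is $\alpha$-strong'' are $\OD(z)$.
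\end{fact}

We need the comparison argument behind this fact for two phalanxes at once.

\begin{lemma}\label{compare}
Let $Q_0$ be a countable $\alpha$-candidate, and let $Q_1$ be a countable $\alpha$-candidate or $W$. Suppose that the coiteration $\cT_0,\cT_1$ of $(W,Q_0,\alpha)$ with $(W,Q_1,\alpha)$ is carried to its end with wellfounded models. Then its length is less than $\Omega$. Moreover, for some $l<2$, $Q_l$ is countable, $\cT_l$ is straight, and the last model of $\cT_l$ is an initial segment of that of $\cT_{1-l}$.
\end{lemma}

\begin{proof}
By the usual analysis of a coiteration, for some $l$ the main branch of $\cT_l$ does not drop and ends in an initial segment of the other last model. If the length is $\Omega+1$, the termination argument lets us choose $l$ so that this branch starts from $W$ and maps $\Omega$ into $\Omega$. So it suffices to show that the branch does not start from $W$.

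Suppose that it does. As $\Omega$ is thick in $W$, the universality argument of \cite[\S3]{CMIP} shows that both main branches start from $W$, do not drop, and end in the same weasel. Their embeddings $i_0,i_1$ have a thick class of common fixed points. By Fact \ref{K}(3) they agree on $W|\omega_1$.

Since $Q_0$ is countable, the main branch of $\cT_0$ starts from the first model of the phalanx. So $i_0$ has a critical point $\kappa<\alpha$. Then $i_1$ has the same critical point and agrees with $i_0$ on $\mathcal P(\kappa)^W$. The first extenders on the two main branches are therefore compatible, which is impossible in a coiteration.
\end{proof}

Our next aim is to witness the failure of Fact \ref{inductive}(1)(c) by a branch through a tree in $L(\R)$. For this we use the familiar direct limits of countable iterates; see \cite[\S8]{Outline}.

\begin{lemma}\label{suslin}
There is a class $\cS$ of countable $F$-premice with the following properties.
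\begin{enumerate}
\item The set of codes of members of $\cS$ is the projection of an $\OD(z)$ tree on $\omega\times\mathrm{Ord}$.
\item $\cS$ contains every model of every countable correct tree on a hull of some $W|\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the countable suitable $F$-premice for which choosing the correct branch is an iteration strategy for countable stacks. Hulls of $W|\theta$ are of this kind, since they and their iterates can be realized in the $K^c$-construction \cite[\S\S2, 9]{CMIP}. Let $\cS_0$ be the set of all countable iterates of such premice, each taken with its degree. This set and the strategies of its members are $\OD(z)$.

The strategies are unique, so the Dodd--Jensen lemma applies. By comparison, the nondropping countable iterates of any $Y\in\cS_0$ form a countably directed system. Its direct limit $Y_\infty$ is wellfounded and depends only on the position of $Y$ in the mouse order. This order is a prewellorder, so the structures $Y_\infty$ have an $\OD(z)$ enumeration by ordinals.

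Let $\cS$ consist of the countable premice that have a near embedding, of the relevant degree, into some $Y_\infty$. Such an embedding factors through a countable iterate of $Y$, so its domain is an $F$-premouse by condensation. Clearly $\cS_0\subseteq\cS$. The tree in (1) searches for such an embedding.
\end{proof}

\begin{definition}
Let $Q$ and $P$ be countable $\alpha$-candidates. A \emph{certificate} for $(Q,P,\alpha)$ is a countable putative tree $\cT$ on this phalanx together with some $Y\in\cS$, such that one of the following holds.
\begin{enumerate}
\item $\cT$ has an illfounded last model.
\item $Y$ and the last model of $\cT$ have a common level, and they continue it by different successor levels.
\item $\cT$ has limit length, some $Y'\ins Y$ is a $Q$-structure for $\mathcal M(\cT)$, and no cofinal branch $b$ has $Y'\ins\mathcal M_b^\cT$.
\end{enumerate}
\end{definition}

In (3) we allow $\mathcal M^\cT_b$ to be illfounded above $Y'$. Apart from the clause $Y\in\cS$, being a certificate is $\Sigma^1_2$ in the codes.

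\begin{lemma}\label{certificate}
Let $P$ be a countable $\alpha$-candidate.
\begin{enumerate}
\item If $(\cT,Y)$ is a certificate for $(Q,P,\alpha)$, then some initial segment of $\cT$ is bad.
\item Suppose that $P$ is not $\alpha$-strong, and $\nu\in[\alpha,\omega_1)$ is a cardinal of $K$. Then $(Q,P,\alpha)$ has a certificate for some $\nu$-strong $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\cT$ is correct. Then the third alternative holds. Since $Y$ is an $F$-premouse, a correct branch would have $Y'$ as its $Q$-structure. So $\cT$ is bad.

(2) Coiterate $(W,P,\alpha)$ with $W$, producing $\cT$ and a correct tree $\cU$. At a limit stage below $\Omega$, the current model of $\cU$ has a $Q$-structure for the common part. Continue $\cT$ by the unique branch with this $Q$-structure, if there is one. We do not check whether the models of $\cT$ are $F$-premice. At stage $\Omega$, branches exist because $\Omega$ is measurable.

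If this process can be carried to its end, Lemma \ref{compare} shows that $P$ is $\alpha$-strong. So it breaks down at a stage below $\Omega$. It reaches an illfounded model, a least disagreement that does not involve an extender, or a limit with no matching branch. These are the three alternatives, with the current model of $\cU$ as $Y$.

Replace $W$ by a sufficiently long $W|\theta$, and collapse everything in a hull containing $P$ and $\nu$. The collapse $Q$ of $W|\theta$ is $\nu$-strong, and the collapse of $Y$ is in $\cS$. The first two alternatives are clearly preserved. For the third, suppose that the collapsed tree has a matching branch. By $\Sigma^1_1$ absoluteness it has one in every extension of the hull in which it is countable. The branch is unique, so it lies in the hull, contrary to elementarity.
\end{proof}

\section{A basis theorem}

We continue to assume $(\ast)$. Fix a successor cardinal $\mu$ of $K$ such that $\nu=(\mu^+)^K$ is countable, and a bijection $e\colon\omega\to\nu$.

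A real $y$ \emph{codes} a $\nu$-candidate $Q_y$ if its even part is the elementary diagram of $Q_y$ under a surjection $q_y\colon\omega\to Q_y$ with $q_y(2n)=e(n)$ for all $n$. The odd part of $y$ is free to carry other information.

\begin{theorem}\label{basis}
Let $T\in L(\R)$ be a tree on $\omega\times\mathrm{Ord}$ such that every $y\in p[T]$ codes a $\nu$-candidate. Suppose that $Q_y$ is $\nu$-strong for some $y\in p[T]$. Then there is such a $y$ which is $\OD(T,e,z)$.
\end{theorem}

We shall choose $y$ by a minimization in $V$, and then characterize it in $L(\R)$. The minimization uses the coarse premice of \cite[\S9]{CMIP}. Recall that a coarse premouse is a transitive structure $\cR$, closed under $\omega$-sequences, with a distinguished ordinal $\delta^\cR$ and enough set theory to carry out the $K^c$-construction up to $\delta^\cR$. In our setting it also computes $F$ correctly below $\delta^\cR$. A \emph{cutoff point} of $\cR$ is an ordinal $\xi>\delta^\cR$ such that $(V_\xi^\cR,\in,\delta^\cR)$ is again a coarse premouse.

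\begin{definition}
Let $1\leq k<\omega$. A \emph{target of room $k$} is a pair $(\cR,\cN)$ such that
\begin{itemize}
\item $\cR$ is a coarse premouse with at least $\delta^\cR\cdot k$ cutoff points,
\item $j(\nu)<\delta^\cR$ and $V_{j(\nu)}^\cR=V_{j(\nu)}$,
\item $\cN$ is a model of the $K^c$-construction of $\cR$ that agrees with $K^c$ below $j(\nu)$.
\end{itemize}
A \emph{realization} of a countable $\nu$-candidate $Q$ in this target is an elementary $\pi\colon Q\to\cN$ that extends $j\res\nu$.
\end{definition}

\begin{fact}[Steel {\cite[\S9]{CMIP}}]\label{realize}
Suppose that $B$ has a realization in a target of room $k+1$, and that $\pi$ realizes $Q$ in a target $(\cR,\cN)$ of room $1$. Then $(B,Q,\nu)$ has no countable bad tree. Further, let $\cT$ be a countable correct tree on this phalanx with last model $P$, and let $R\ins P$ be a $\nu$-candidate.
\begin{enumerate}
\item If $\cT$ is straight and $R=P$, then $R$ has a realization $\sigma$ in $(\cR,\cN)$ with $\sigma\circ i^\cT=\pi$.
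\item If the main branch starts from $Q$ and (1) does not apply, then $R$ has a realization in a target $(\cR,\cN')$, where $\cN'$ precedes $\cN$ in the construction.
\item If the main branch starts from $B$, then $R$ has a realization in a target $(\cR',\cN')$ of room $k$ with $\cR'\in\cR$.
\end{enumerate}
\end{fact}

Clause (3) comes from the proof of \cite[Theorem 9.14]{CMIP} rather than from its statement, so we explain how the fact is read off.

No extender of $\cT$ has its critical point in $[\mu,\nu]$. So $\cT$ is also a tree on $(B,Q,\mu)$. The two given realizations agree well past $j(\mu)$, and they form a realization of this phalanx in the sense of \cite{CMIP}. By Theorem 9.14 there, a countable putative tree has a realizable maximal branch or a realizable last model. Realizable models are $F$-premice, and correct branches are unique. This excludes bad trees and gives (1) and (2). To pass from $P$ to a proper initial segment, one resurrects its image. This does not affect the map below $\nu$, since $\nu$ is a cardinal in all models of $\cT$.

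The proof of that theorem fixes an injection of the nodes of $\cT$ into $\omega$, and defines from it when a node \emph{survives} at a later node. A node $\gamma$ is a \emph{break point} at $\eta>\gamma$ if no node $\leq\gamma$ survives at an immediate successor in $(\gamma,\eta]$. A realization has \emph{enough room} if each of its coarse premice has at least $\omega\cdot r+c$ cutoff points. Here $c$ is finite, and $r<\delta$ is the rank of the tree that searches for a realizable maximal branch through the node. These ranks exist because $\cT$ is correct. The break point case of the induction is the following.
\begin{quote}
If $\gamma$ is a break point at $\eta$, then a realization of the models up to $\gamma$ with enough room extends to one of the models up to $\eta$ with enough room, in which the coarse premouse at $\eta$ is an element of the one at $\gamma$.
\end{quote}

For (3), assign the number $0$ to the node of $Q$. Then neither root survives at any later node, so the node of $Q$ is a break point at the last node. This gives $\cR'\in\cR$. The agreement below $j(\nu)$ is part of being a realization, since the first index of $\cT$ is above $\nu$.

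It remains to account for room. Each new coarse premouse arises from the one at the tree predecessor by cuts at cutoff points, Skolem hulls and background ultrapowers. Only the cuts use up room. At the nodes above $B$, keep $\delta\cdot k+\omega\cdot r+c$ cutoff points in place of $\omega\cdot r+c$. This is possible at $B$ by hypothesis, and every inequality in the induction is preserved by adding $\delta\cdot k$ on the left. So $\cR'$ has room $k$.

\begin{lemma}\label{strongreal}
If a countable $\nu$-candidate has a realization in a target of room $1$, then it is $\nu$-strong. If it is $\nu$-strong, then it has a realization in a target of room $2$.
\end{lemma}

\begin{proof}
Let $B$ be a hull of $W|\theta$ containing all ordinals $\leq\nu$. Composing its embedding with $j$ realizes $B$ in $((V_\zeta,\in,\Omega),K^c|j(\theta))$, which is a target of room $3$ for a suitable $\zeta$.

If $Q$ has a realization in a target of room $1$, then by Fact \ref{realize} no such $(B,Q,\nu)$ has a countable bad tree. So $(W,Q,\nu)$ is iterable, and $Q$ is $\nu$-strong.

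Now let $Q$ be $\nu$-strong. Collapse the witnessing tree and embedding in a hull. We get a countable correct tree on some such $B$, and an embedding of $Q$ into an initial segment $R$ of its last model that is the identity on $\nu$. Regard the tree as a tree on $(B,B,\nu)$. Fact \ref{realize}, with $k=2$, realizes $R$ in a target of room $2$. Compose the two embeddings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{basis}]
For a premouse $R$ and a map $s\colon\nu\to R$, let $T(R,s)$ be the tree whose branches are the triples $(y,f,q)$ such that
\begin{itemize}
\item $(y,f)\in[T]$,
\item $q\colon\omega\to R$, and $q(2n)=s(e(n))$ for all $n$,
\item $R$ satisfies the diagram coded by $y$ under the assignment $q$.
\end{itemize}
Thus $q_y(n)\mapsto q(n)$ is an elementary embedding from $Q_y$ to $R$ extending $s$. Order the branches lexicographically, using the order of construction of $R$ for the last coordinate. Write $T(R)$ for $T(R,\mathrm{id})$. If $T(R)$ is illfounded, let $\ell(R)$ be the real $y$ on its leftmost branch.

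A realization $\sigma\colon R\to\cN$ induces a map from $T(R)$ to $T(\cN,j\res\nu)$, by acting on the last coordinate. This map preserves the lexicographic order.

Call $y\in p[T]$ \emph{stable} if $Q_y$ is $\nu$-strong and the following holds.
\begin{quote}
Suppose that $B$ is $\nu$-strong, $\cT$ is a countable correct tree on $(B,Q_y,\nu)$, and $R$ is an initial segment of the last model of $\cT$ such that $T(R)$ is illfounded. Then $\ell(R)=y$.
\end{quote}
By Fact \ref{inductive}, the set of stable reals is $\OD(T,e,z)$. We show that it has exactly one element.

\vskip0.5\baselineskip
\textbf{Claim 1.} There is a stable real.

\vskip0.5\baselineskip
\textbf{Proof of Claim 1.}
By the hypothesis and Lemma \ref{strongreal}, there is a target $(\cR,\cN)$ of room $1$ for which $T(\cN,j\res\nu)$ is illfounded. Choose one with $\cR$ of least rank, and then with $\cN$ as early as possible in the construction of $\cR$. Let $(y,f,q)$ be the leftmost branch of this tree. It gives a realization $\pi\colon Q_y\to\cN$ with $\pi\circ q_y=q$. By Lemma \ref{strongreal}, $Q_y$ is $\nu$-strong.

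Let $B$, $\cT$ and $R$ be as in the definition of stability. Some candidate embeds elementarily into $R$, so $R$ is suitable, and hence a $\nu$-candidate. By Lemma \ref{strongreal}, $B$ has a realization in a target of room $2$. So Fact \ref{realize} applies with $k=1$.

If $R$ is realized in $(\cR',\cN')$, then $T(\cN',j\res\nu)$ is illfounded. Thus case (3) contradicts the choice of $\cR$, and case (2) contradicts the choice of $\cN$. So case (1) holds, and there is a realization $\sigma\colon R\to\cN$ with $\sigma\circ i^\cT=\pi$.

Since $i^\cT$ is the identity on $\nu$, the triple $(y,f,i^\cT\circ q_y)$ is a branch of $T(R)$. The map induced by $\sigma$ preserves the order and sends this branch to the leftmost branch $(y,f,q)$. Hence it is the leftmost branch of $T(R)$, and $\ell(R)=y$.
\hfill$\blacksquare$

\vskip0.5\baselineskip
\textbf{Claim 2.} There is at most one stable real.

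\vskip0.5\baselineskip
\textbf{Proof of Claim 2.}
Let $y_0$ and $y_1$ be stable. The phalanxes $(W,Q_{y_l},\nu)$ are iterable by Fact \ref{inductive}. Compare them and apply Lemma \ref{compare}. Replace $W$ by a sufficiently long $W|\theta$, and collapse the comparison in a hull containing $y_0$ and $y_1$.

We obtain one $\nu$-strong $B$ and countable correct trees $\cT_l$ on $(B,Q_{y_l},\nu)$. By symmetry, we may assume that $\cT_0$ is straight and that its last model $R$ is an initial segment of the last model of $\cT_1$. The embedding $i^{\cT_0}$ shows that $T(R)$ is illfounded. By stability, $y_0=\ell(R)=y_1$.
\hfill$\blacksquare$

\vskip0.5\baselineskip
The unique stable real is as required.
\end{proof}

\section{Main Theorem}

We first show that full models compute the core model correctly. This step does not use $\UB$.

\begin{theorem}\label{correct}
Assume $(\ast)$. Let $M$ be a full model with $z\in M$. Suppose that $M$ satisfies $(\ast)$ for the base $a$ and for an operator that agrees with $F$ on the sets hereditarily countable in $M$. Then $K^M|\omega_1^M=K|\omega_1^M$, and $\omega_1^M$ is a limit cardinal of $K^M$.
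\end{theorem}

\begin{proof}
Let $\beta<\omega_1^M$, and let $x\in M$ code $\beta$ and $z$. Since $K|\omega_1$ is $\OD(z)$, the set $C(x)$ contains a code for $K|\beta$ and codes for all ordinals below $(\beta^+)^K$. By fullness, $K|\beta\in M$ and $(\beta^+)^K<\omega_1^M$. Thus $\omega_1^M$ is a limit of cardinals of $K$.

Badness of trees countable in $M$ is absolute between $M$ and $V$. Indeed, $M$ recognizes $F$-premice. If such a tree has a correct cofinal branch in $V$, that branch is unique, so it belongs to $M$ by fullness.

We prove the following by induction on the cardinals $\alpha<\omega_1^M$ of $K$.
\begin{enumerate}
\item[(a)] $\alpha$ is a cardinal of $K^M$, and $K^M|\alpha=K|\alpha$.
\item[(b)] An $\alpha$-candidate that is countable in $M$ is $\alpha$-strong in $M$ if and only if it is $\alpha$-strong in $V$.
\end{enumerate}

Statement (a) is clear for the least cardinal and at limits. Let $\alpha=(\beta^+)^K$. We use (b) for $\beta$, and Fact \ref{inductive}(2) in both $M$ and $V$. The premouse $K|\alpha$ is countable in $M$ and $\beta$-strong, so its levels projecting to $\beta$ are levels of $K^M$. Conversely, a level of $K^M$ projecting to $\beta$ is a level of a candidate that is $\beta$-strong in $M$, and hence it is a level of $K$. This proves (a).

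For (b), let $P$ be an $\alpha$-candidate that is countable in $M$. Suppose first that $P$ is not $\alpha$-strong in $M$. Then $M$ has a candidate $Q$ and a bad tree that violate Fact \ref{inductive}(1)(c). By induction, $Q$ is $\beta$-strong in $V$ for all cardinals $\beta<\alpha$ of $K$. The tree is bad in $V$. So $P$ is not $\alpha$-strong in $V$.

Now suppose that $P$ is not $\alpha$-strong in $V$. Let $\nu=(\alpha^{++})^K<\omega_1^M$. Choose in $M$ a bijection $e\colon\omega\to\nu$ and a real $x$ coding $P$, $K|\nu$, $e$ and $z$. Consider the set of reals $y$ that code a $\nu$-candidate $Q_y$ and whose odd part codes a certificate for $(Q_y,P,\alpha)$. By Lemma \ref{suslin} and the Shoenfield tree construction, this set is $p[T]$ for an $\OD(x)$ tree $T$.

By Lemma \ref{certificate}(2), $Q_y$ is $\nu$-strong for some $y\in p[T]$. Theorem \ref{basis} gives such a $y$ in $C(x)$, and hence in $M$. By induction, $Q_y$ is $\beta$-strong in $M$ for all cardinals $\beta<\alpha$ of $K^M$. By Lemma \ref{certificate}(1), $M$ has a countable bad tree on $(Q_y,P,\alpha)$. So $P$ is not $\alpha$-strong in $M$, by Fact \ref{inductive} applied there. This completes the induction.
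\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) By Fact \ref{cmi}, it suffices to show that $M_1^{F,\#}(a)$ exists for each operator $F$ and countable base $a$. Suppose that it does not. Extend $F$ by Lemma \ref{extend}. Let $\lambda=\beth_{\omega_1}$, and take $\theta$ and $u$ from Lemma \ref{full}.

Apply Lemma \ref{measurable} to a base $X\supseteq V_\theta$. We get an inner model $V'\supseteq V_\theta$ of $\ZFC$ with a measurable cardinal $\Omega>\theta$. Since $F$ relativizes well, $V'$ contains $F\res V'_\Omega$. It has the same $L(\R)$ and the same countable $(\omega_1+1)$-iterable premice as $V$. So $(\ast)$ holds in $V'$. Let $K$ and $z$ be as in Section 4, computed there.

Let $N$ be a hull of a large rank of $V'$ containing $\lambda$, $u$, $z$, $\Omega$ and $F\res V'_\Omega$. Let $g$ be $\Coll(\omega,\bar\lambda)$-generic over $N$, and put $M=N[g]$. Then $M$ is full. It satisfies $(\ast)$ by Fact \ref{K}(1). Its operator agrees with $F$, because $F$ condenses and determines itself on generic extensions. By Theorem \ref{correct} in $V'$, $\omega_1^M$ is a limit cardinal of $K^M$. But Fact \ref{K}(1) and (2) give
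\[
\omega_1^M=(\bar\lambda^+)^N=(\bar\lambda^+)^{K^N}=(\bar\lambda^+)^{K^M}.
\]
This is a contradiction.

\vskip0.5\baselineskip
(2) By Fact \ref{after}(1), every set has a sharp. For each formula $\varphi$, let
\[
A_\varphi=\{(r,s)\in\R^2\mid L(\R)\models\varphi(r,s,\vec\gamma)\},
\]
where $\vec\gamma$ is an increasing tuple of indiscernibles for $L(\R)$. By part (1) and Fact \ref{after}(2), $A_\varphi$ has a scale with all norms in $L(\R)$. Let $f_\varphi$ be the associated uniformizing function, made total by a constant value. Each digit of $f_\varphi$ is computed from finitely many norms, so its digit sets are in $L(\R)$.

Fix a cardinal $\kappa$. Let $N$ be a hull of a large rank containing sequences of $\kappa$-pairs for all these digit sets. Let $M$ be any extension of $N$ by a poset of size at most $\bar\kappa$, and put $\tau=\R\cap M$. By Lemma \ref{capture}, $\tau$ is closed under every $f_\varphi$.

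Every element of $L(\R)$ is ordinal definable there from a real. It follows that the elements definable from indiscernibles and members of $\tau$ form an elementary substructure of $L(\R)$, whose set of reals is $\tau$. Hence $\tau^\#$ is the restriction of $\R^\#$ to parameters from $\tau$. Also $\tau^\#=(\R^\#)^M$, since $N$ and its generic extensions compute sharps correctly.

Applying this to two extensions $N[g]\subseteq N[g][h]$, we get $(\R^\#)^{N[g]}\subseteq(\R^\#)^{N[g][h]}$. By elementarity, and since $\kappa$ was arbitrary,
\[
(\R^\#)^{V[G]}\subseteq(\R^\#)^{V[G][H]}
\]
for all set generic $G$ and $H$. Sending indiscernibles to indiscernibles and fixing the reals now gives the required embedding.
\end{proof}

\begin{proof}[Proof of Corollary \ref{equiv}]
Theorem \ref{main} shows that (1) implies (2). The other implications are Fact \ref{after}(3). Statement (2) is clearly preserved by set forcing. The last assertion follows from Theorem \ref{steelwoodin}.
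\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
For $\kappa<\lambda$, a Skolem hull argument reduces any $\kappa$-pair to one of size at most $2^\kappa$. So $V_\lambda$ is a model of $\ZFC+\UB$, and the proof of Theorem \ref{main} applies in it. The sets of reals of $L(\R)$ all belong to $L_\lambda(\R)$, and $V_\lambda[G]$ has the same $\R^\#$ as $V[G]$ for every poset in $V_\lambda$. Both conclusions follow.
\end{proof}

\section{Questions}

The inductive definition of $K$ has length $\omega_1$, so our proof uses sets beyond the projective hierarchy even to reach the first Woodin cardinal. It does not settle the projective analogue of Theorem \ref{main}(2), which goes back to \cite{FMW}.

\begin{question}
If every projective set is universally Baire, is the projective theory of the reals generically absolute?
\end{question}

Theorems \ref{basis} and \ref{correct} use little about $L(\R)$ itself. The restriction to $L(\R)$ comes mainly from Fact \ref{cmi}.

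\begin{question}
Let $A\subseteq\R$, and suppose that every set of reals in $L(A,\R)$ is universally Baire. Does $\AD$ hold in $L(A,\R)$?
\end{question}

\end{document}
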